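\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sln}{s\ell_n}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
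\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{On the classification of rational $W$-algebras of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We find all nilpotent elements $f\in\sln$ and all complex numbers $k\neq -n$ for which the simple $W$-algebra $W_k(\sln,f)$ is rational, semisimple or lisse. Each of these properties holds exactly for the exceptional pairs of Kac and Wakimoto. We also find all pairs $(k,f)$ for which $W_k(\sln,f)$ is quasi-lisse.

\section{Introduction}

There are three common ways to express that a vertex operator algebra $V$ belongs to a rational conformal field theory:

(a) $V$ is \emph{rational} in the sense of \cite{KW}: the number of its irreducible modules is finite, and their normalized characters converge on the upper half-plane $\CC^+$ and span a representation of $SL_2(\ZZ)$;

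(b) $V$ is \emph{semisimple}: all its modules are completely reducible;

(c) $V$ is \emph{lisse}: its associated variety $X_V$ is a point.

\noindent Here, and in the rest of the paper, modules over a $W$-algebra are positive energy modules. If $X_V$ has finitely many symplectic leaves, then $V$ is called \emph{quasi-lisse}.

Kac and Wakimoto \cite{KW} asked which simple $W$-algebras $W_k(\fg,f)$ are rational. They examined the characters obtained by quantum Hamiltonian reduction from admissible modules, and called a pair $(k,f)$ exceptional when these characters pass a convergence test. Their main theorems \cite[Theorems 3.1 and 3.2]{KW}, together with the principal case, say that $(k,f)$ is exceptional for $\sln$ iff
\begin{equation}\label{eq:adm}
k=-n+\frac pu,\qquad p,u\in\NN,\quad (p,u)=1,\quad p\ge n,
\end{equation}
and $f$ lies in the open orbit $\OO_u$ of the variety $\{X\in\sln\mid X^u=0\}$. This orbit has the partition $(u,\dots,u,s)$ with $0\le s<u$, and it is principal if $u\ge n$. Their Conjecture D states that $W_k(\fg,f)$ is semisimple iff $(k,f)$ is exceptional.

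The exceptional pairs of the other types were listed in \cite{EKV}, and the ``if'' part of the conjecture is now a theorem. Arakawa proved that exceptional $W$-algebras are lisse \cite{A2}. Their semisimplicity was proved by Arakawa for principal $f$ \cite{A3}, by Arakawa and van Ekeren in type $A$ \cite{AE}, and by McRae in general \cite{M}.

The ``only if'' part is false outside type $A$, where there are lisse, and even semisimple, $W$-algebras at non-admissible levels \cite{Ka}, \cite{AM}, \cite{ACK}. In type $A$ the results of \cite{A2}, \cite{A3}, \cite{AEM} settle the case when $k$ has the form \eqref{eq:adm} and $f^u=0$, because $W_k(\sln,f)$ is then the reduction of an admissible affine vertex algebra $V_k(\sln)$. They do not apply to other levels. Nor do they apply when $f^u\ne0$, since the reduction of $V_k(\sln)$ then vanishes. For $f=0$, Adamovi\'c, Dai and Sun \cite{ADS} have recently found all quasi-lisse $V_k(\fg)$, in all types, and Shan, Yan and Zhao \cite{SYZ} have conjectured a description of their associated varieties.

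In this paper we solve the classification problem for $\sln$, for every $f$ and every $k\ne-n$. We prove that \emph{each of the properties (a), (b), (c) holds for $W_k(\sln,f)$ iff the pair $(k,f)$ is exceptional}, and that in all other cases there are uncountably many irreducible modules (Theorem \ref{th:B}). In particular, Conjectures D and PB of \cite{KW} hold for $\sln$. We deduce this from a second classification: \emph{$W_k(\sln,f)$ is quasi-lisse iff it has finitely many irreducible highest weight modules, iff $k$ has the form \eqref{eq:adm} and $f^u=0$} (Theorem \ref{th:A}). The new part of both theorems is the necessity of the conditions on $(k,f)$.

The proof goes as follows. By \cite{A1}, the vacuum module of $W_k(\sln,f)$ is always the reduction of some irreducible highest weight module $L$ over the affine Lie algebra. We regard the numerator of $\ch L$ as a function on a lattice. The substitution $\tau\mapsto-1/\tau$ in the trace functions replaces this function by its Fourier transform. If there are few modules, then a symmetrization of the Fourier transform has discrete support. On the other hand, the numerator is given by inverse Kazhdan--Lusztig polynomials, and the structure of the cells of type $\tilde A_{n-1}$ allows discrete support only if $L$ is admissible.

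Some of these ideas have appeared before. We use Zhu's recursion for trace functions and adapt his lowest term argument \cite{Z} to distributions. Integral $S$-transformations of non-modular characters were studied in \cite{CM}. A relation between quasi-lisse affine vertex algebras and cells attached to distinguished orbits was conjectured in \cite{SYZ}. Bezrukavnikov, Krylov and Suzuki \cite[Appendix B]{KS} showed that certain cells of this kind give quasi-polynomial numerators; our Proposition \ref{prop:cell} goes in the opposite direction.

\section{Kazhdan--Lusztig polynomials of type $\tilde A_{n-1}$.}

\subsection{A growth estimate.}

Let $\cW$ be the affine Weyl group of type $\tilde A_{n-1}$, $n\ge2$, with length function $\ell$ and sign character $\epsilon$. Let $R=\CC[\cW]$. Its center $Z$ consists of the $S_n$-invariants in the group algebra of the translation lattice, and $R$ is a finitely generated $Z$-module.

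Let $b_w=\sum_yP_{y,w}(1)\,y$ be the Kazhdan--Lusztig basis of $R$, and let $D_w(r)$ be the coefficient of $b_w$ in $r\in R$. Then
\[
D_w(y)=\epsilon(w)\epsilon(y)\,Q_{w,y}(1),\qquad y\in\cW,
\]
where the $Q_{w,y}$ are the inverse Kazhdan--Lusztig polynomials. They have non-negative coefficients and vanish unless $y\ge w$. The numbers $Q_{w,y}(1)$ were estimated in \cite{GK} in order to prove convergence of numerators. To take Fourier transforms we need a polynomial bound.

\begin{proposition}\label{prop:growth}
For each $w\in\cW$ there is a constant $C$ such that $Q_{w,y}(1)\le C(1+\ell(y))^{n(n-1)}$ for all $y\in\cW$.
\end{proposition}

\begin{proof}
We first reduce to a special case. Let $s$ be a simple reflection with $ws>w$. Applying $D_{ws}$ to the identity $y+ys=\sum_vD_v(y)\,b_vb_s$, we get
\[
Q_{ws,y}(1)+Q_{ws,ys}(1)=\sum_{v:\,vs>v}D_{ws}(b_vb_s)\,Q_{v,y}(1)\ \ge\ Q_{w,y}(1).
\]
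Here we used that, for $vs>v$, the number $D_{ws}(b_vb_s)$ is non-negative, vanishes unless $\epsilon(v)=\epsilon(w)$, and equals $1$ for $v=w$. A similar inequality holds on the left. So we may replace $w$ by any $w'=w_1ww_2$ with $\ell(w')=\ell(w_1)+\ell(w)+\ell(w_2)$.

One can choose $w'$ shortest in $S_nw'S_n$, where $S_n$ is the stabilizer of a vertex $o$ of the fundamental alcove $\mathsf A$. Indeed, let $\mathsf C$ be an open Weyl chamber containing a vector that leads from an interior point of $\mathsf A$ to one of $w\mathsf A$. Take vertices $o_1,o_2\in\cW o$ deep in $o-\mathsf C$ and $o+\mathsf C$, respectively. Let $\mathsf A_1\subset o_1+\mathsf C$ and $\mathsf A_2\subset o_2-\mathsf C$ be the alcoves at these vertices. Then $\mathsf A_1,\mathsf A,w\mathsf A,\mathsf A_2$ lie in this order on a minimal gallery, and no wall through $o_1$ or $o_2$ separates $\mathsf A_1$ from $\mathsf A_2$. We take for $w'$ the relative position of $\mathsf A_1$ and $\mathsf A_2$.

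Assume then that $w$ is shortest in its double coset. The double cosets correspond to vector bundles of rank $n$ and degree $0$ on $\PP^1$. Let $\lambda_1\ge\dots\ge\lambda_n$ and $\mu_1\ge\dots\ge\mu_n$ be the splitting types for $w$ and $y$; then $|\mu_i|=O(1+\ell(y))$. Let $E=\bigoplus_i\cO(\mu_i)$ and
\[
S=H^1(\PP^1,\mathcal{E}nd\,E)=\bigoplus_{i<j}H^1(\PP^1,\cO(\mu_j-\mu_i)).
\]
Triangular transition matrices define a family of bundles $\{E_s\}_{s\in S}$ with $E_0=E$. It is equivariant for the torus $T=(\CC^\times)^n\times\CC^\times$, which scales the summands of $E$ and rotates $\PP^1$. A one-parameter subgroup of $T$ contracts $S$ to $0$. The map from $S$ to the stack of bundles is smooth at $0$, hence everywhere.

By \cite{KT1}, $Q_{w,y}(1)$ is the total dimension of the stalk at $y$ of the intersection complex of the Schubert variety of codimension $\ell(w)$ in the thick flag manifold. This manifold parametrizes bundles on $\PP^1$ with a formal trivialization at $0$ and a flag at $\infty$. By our assumption on $w$, the Schubert variety is the closure of the locus where the splitting type is $\lambda$. Therefore $Q_{w,y}(1)$ is the total dimension of the stalk at $0$ of $IC(\bar S_\lambda)$, where $S_\lambda\subset S$ is the locus of splitting type $\lambda$.

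Let $Y\to S$ be the projective morphism whose fiber over $s$ consists of the chains of subsheaves $F_1\subset\dots\subset F_{n-1}\subset E_s$, with $F_i$ of rank $i$ and degree $\lambda_1+\dots+\lambda_i$. The stack of such chains is smooth \cite{La}, so $Y$ is smooth. A chain exists if $s\in S_\lambda$. It can exist only if the splitting type of $E_s$ dominates $\lambda$, that is, if $s\in\bar S_\lambda$. Thus the image of $Y$ is $\bar S_\lambda$. By the decomposition theorem, a shift of $IC(\bar S_\lambda)$ is a summand of the direct image of $\CC_Y$. Because of the contraction, the stalk of this direct image at $0$ is $H^*(Y)$. Hence $Q_{w,y}(1)\le\dim H^*(Y)$.

A $T$-fixed point of $Y$ lies over $0$, and each of its sheaves $F_i$ is a sum of $i$ sheaves of the form $\cO(\mu_j)(-a[0]-b[\infty])$ with $0\le a,b\le O(1+\ell(y))$. So there are $O((1+\ell(y))^{n(n-1)})$ fixed points. The Bia\l ynicki-Birula decomposition for a generic one-parameter subgroup contracting $S$ shows that their number equals $\dim H^*(Y)$.
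\end{proof}

\subsection{An application of the theory of cells.}

We normalize the cell preorders so that $Rb_w$ lies in the span of the $b_y$ with $y\le_Lw$. Thus $\{1\}$ is the highest cell, and it carries the sign representation. We need the following facts.

(C1) In a product of symmetric groups the left cell modules are irreducible. If $y\ge_Lv$ and $y$ is not in the left cell of $v$, then the shape of the cell module of $y$ is strictly below that of $v$ in the dominance order (see \cite{Ge}).

(C2) Let $\fc$ be a two-sided cell of $\cW$. Identify the bimodule $R_\fc=R_{\le\fc}/R_{<\fc}$ with Lusztig's unital algebra $J_\fc$ by $b_y\mapsto t_y$. Then the left action of $R$ commutes with right multiplication in $J_\fc$, and the right action commutes with left multiplication. There is a trace $\theta$ on $J_\fc$ with $\theta(t_yt_v)=\delta_{yv,1}$ \cite[Chapters 18 and 20]{L1}. The same holds for the extended affine Weyl group $\tilde\cW=\ZZ\ltimes\cW$ of $GL_n$.

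(C3) For each two-sided cell $\tilde\fc$ of $\tilde\cW$, the algebra $J_{\tilde\fc}$ is a matrix algebra over the complexified representation ring of a product of general linear groups \cite{X}. This ring is an integral domain.

(C4) The only finite two-sided cell of $\cW$ is $\{1\}$ \cite[Theorem 8.1]{L2}.

\smallskip
Let $W_0\subset W'$ and $W''$ be finite standard parabolic subgroups of $\cW$. Let $\sigma$ be the irreducible (Specht) representation of $W'$ generated by the product of the positive roots of $W_0$. Let $e'$ be an element of the simple ideal of $\CC[W']$ corresponding to $\sigma$, and let $e''=\sum_{y\in W''}y$.

\begin{proposition}\label{prop:cell}
Let $w$ be shortest in $W_0w$ and longest in $wW''$, and let $\Phi(r)=D_w(e're'')$, $r\in R$. Suppose that $\Phi(w)\ne0$, and that $\Phi(\fa R)=0$ for an ideal $\fa$ of finite codimension in $Z$. Then $w=1$.
\end{proposition}

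\begin{proof}
Let $\fc$ be the two-sided cell of $w$. We first show that $\Phi$ does not vanish on $R_{\le\fc}$.

Write $w=v\bar w$, where $v\in W'$ and $\bar w$ is shortest in $W'w$. Let $R'$ be the span of the cosets $W'y$ with $y<\bar w$. It is a left $\CC[W']$-module annihilated by $D_w$, and $b_{y\bar w}\equiv b_y\bar w \pmod{R'}$ for $y\in W'$. Hence $D_w(a\bar w)=\delta(a)$ for $a\in\CC[W']$, where $\delta$ is the restriction of $D_v$ to $\CC[W']$. All elements of $wW''$ are $\le w$, so $we''\in\CC[W']\bar w+R'$. Since $\Phi(w)\neq0$, the functional $r\mapsto\delta(e'r)$ on $\CC[W']$ is non-zero.

Let $X$ be the $W'$-module of all functionals $r\mapsto\delta(ar)$, $a\in\CC[W']$. For a simple reflection $s\in W_0$ we have $sv>v$, so $\delta(sr)=-\delta(r)$. Thus $X$ is a quotient of $\mathrm{Ind}_{W_0}^{W'}\epsilon$. By Young's rule, the shapes of its constituents are dominated by that of $\sigma$.

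The module $X$ lies in the span of the $D_y$ with $y\in W'$, $y\ge_Lv$. Let $X'\subset X$ consist of the functionals vanishing on $\CC[W']b_v$. By (C1), $b_v$ generates its left cell module $\sigma'$. Hence $X/X'\cong\sigma'$, and $X'$ involves only those $D_y$ for which $y$ is outside the left cell of $v$. By (C1) again, the shapes in $X'$ are strictly below that of $\sigma'$, so $\sigma$ does not occur in $X'$. But $r\mapsto\delta(e'r)$ lies in the $\sigma$-isotypic part of $X$. Therefore $\delta(e'ab_v)\ne0$ for some $a\in\CC[W']$. As $b_we''=|W''|b_w$, we obtain
\[
\Phi(ab_w)=|W''|\,\delta(e'ab_v)\ne0 .
\]

Since $\Phi$ vanishes on $R_{<\fc}$, it defines a non-zero functional on $R_\fc=J_\fc$. By (C2), the left action of $e'$ and the right action of $e''$ are multiplications by some $j',j''\in J_\fc$. So
\[
\Phi(j)=\theta(j'jj''t_{w^{-1}})=\theta(j\xi),\qquad\text{where } \xi=j''t_{w^{-1}}j'\ne0 .
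\]
Each $z\in Z$ acts on $J_\fc$ as multiplication by a central element. Since $\Phi(\fa J_\fc)=0$ and the form defined by $\theta$ is non-degenerate, $\fa\xi=0$.

Let $\tilde\fc\supset\fc$ be the two-sided cell of $\tilde\cW$. Then $J_\fc$ is a $Z$-submodule of $J_{\tilde\fc}$. As $Z$ is central in $\CC[\tilde\cW]$, it acts on $J_{\tilde\fc}$ by central elements. By (C3), a central element which annihilates $\xi\ne0$ is zero. Hence $\fa R_\fc=0$. But $R_\fc$ is a finitely generated $Z$-module, so it is finite-dimensional. By (C4), $w=1$.
\end{proof}

\section{Trace functions of $W_k(\sln,f)$.}

\subsection{The reduction functor and standard modules.}

Let $\fg=\sln$ with the trace form $(\,.\,|\,.\,)$. Let $\fh\cong\fh^*$ be the diagonal Cartan subalgebra, $\Delta$ the set of roots, $Q$ the root lattice and $W$ the Weyl group. Fix $k$ such that $\kappa=k+n\ne0$.

Let $f$ be a nilpotent matrix in Jordan form, and let $m$ be the size of its largest block. Let $x\in\fh$ act on the $j$-th vector of each Jordan chain by $\mathrm{const}-j$. The eigenspaces of $\ad x$ form a good even grading $\fg=\bigoplus_{j\in\ZZ}\fg_j$, with $f\in\fg_{-1}$, and $\fg_j\ne0$ iff $|j|<m$. Let $\fn=\fg_{>0}$, and let $\rho_\fn$ be the half sum of its roots.

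Choose positive roots $\Delta^0_+$ for $\fg_0$. Let $\rho_0$ be their half sum and $W_0$ the Weyl group of $\fg_0$. As positive roots of $\fg$ we take $\Delta^0_+$ together with the roots of $\fg_{<0}$, so that $\rho=\rho_0-\rho_\fn$. Put
\[
d=\dim\fg_0=\dim\fg^f,\qquad \Pi(\nu)=\prod_{\alpha\in\Delta^0_+}(\nu|\alpha),\qquad \rho'=\rho_0+\rho_\fn,\qquad \nu_0=\rho'-\kappa x .
\]

Let $W^k=W^k(\fg,f)$ be the homology of the BRST complex $V^k(\fg)\otimes F$, where $F$ is the ghost system of $\fn$ \cite{KRW}. We give it the conformal vector $\omega$ defined by $x$, with central charge $c_k=d-12|\nu_0|^2/\kappa$. Its modules correspond to the Ramond twisted modules of \cite{KW}; see \cite{A1}. Let $I$ be the maximal ideal of $W^k$, and let
\[
V=W^k/I=W_k(\fg,f).
\]

The vertex algebra $W^k$ is strongly generated by $d$ fields. Its Zhu algebra $A$ is the finite $W$-algebra \cite{DK}, and $\mathrm{gr}\,A$ is the algebra of functions on the Slodowy slice $S_f$. The center of $U(\fg)$, which we identify with $\CC[\fh]^W$, is a central subalgebra of $A$. For $a\in W^k$ we denote by $[a]$ its class in $A$ and by $o(a)$ its zero mode. The Zhu algebra of $V$ is $A/[I]$.

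Let $\mathsf P=\{\nu\in\fh\mid(\nu|\alpha)\in\NN\text{ for all }\alpha\in\Delta^0_+\}$. This set is Zariski dense in $\fh$. Denote by $M(\nu)$ and $L(\nu)$ the Verma and the irreducible $\hat\fg$-modules of level $k$ with finite highest weight $\nu-\rho$. For $\nu\in\mathsf P$, let $M_0(\nu)$ be the corresponding parabolic Verma module with respect to $\fg_0$. All these modules are graded by the Sugawara operator.

For a $\hat\fg$-module $M$, let $M^x$ be its twist by the automorphism
\[
at^j\mapsto at^{j+i}+\delta_{j,0}(x|a)K,\qquad a\in\fg_i .
\]
Let $H(M)$ be the BRST homology of $M^x\otimes F$. This is the ``$-$'' reduction; our choice of positive roots absorbs the usual twist by the longest element of $W$. On the complex, $L_0$ is the sum of the Sugawara operator of $M$, the ghost energy and a constant. The following theorem of Arakawa rests, in part (c), on \cite{BK}.

\begin{theorem}[{\cite[Section 5]{A1}}]\label{th:Ar}
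\begin{enumerate}
\item[(a)] On the parabolic category $\cO$ with respect to $\fg_0$, the homology is concentrated in one degree, and $H$ is an exact functor to $W^k$-modules.
\item[(b)] For $\nu\in\mathsf P$, the module $H(M_0(\nu))$ is generated by its top component. The latter is the $A$-module of Whittaker coinvariants of the top of $M_0(\nu)$. In particular, $\zeta\in\CC[\fh]^W$ acts on it by $\zeta(\nu)$.
\item[(c)] For $\nu\in\mathsf P$, the module $H(L(\nu))$ is irreducible or zero.
\end{enumerate}
\end{theorem}

For a module $N$ with finite-dimensional $L_0$-eigenspaces, let
\[
T_N(a,\tau)=\tr_No(a)\,q^{L_0-c_k/24},\qquad q=e^{2\pi i\tau}.
\]
The graded components of the $\hat\fg$-modules $M$ that we consider have finite length over $\fg$. So $M$ has, up to any given degree, a finite composition series. By (a), the series $T_{H(M)}$ depends only on $\ch M$, and it is additive for sums of characters which are finite in each degree.

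Let $U$ be the universal affine vertex algebra of $\fg_0$ for the invariant form whose restriction to $\fh$ is
\[
\langle z,z\rangle=\kappa(z|z)-\sum_{\alpha\in\Delta_+^0}(\alpha|z)^2 .
\]
Give it the conformal vector $\omega_U=\omega^{\rm Sug}+\partial(x-\rho_\fn/\kappa)$. For $\nu\in\mathsf P$, let $N_\nu$ be the $U$-module induced from the irreducible $\fg_0$-module with highest weight $\nu-\nu_0$. Thus $N_{\nu_0}=U$. The next lemma is a form of the Miura realization (cf.~\cite{G}).

\begin{lemma}\label{lem:wak}
There is a homomorphism $W^k\to U$ with $\omega\mapsto\omega_U$, which has the following property. For each $\nu\in\mathsf P$ there is a module $\tilde M(\nu)$ in the parabolic category $\cO$ such that $\ch\tilde M(\nu)=\ch M_0(\nu)$ and $H(\tilde M(\nu))\cong N_\nu$. Consequently $T_{H(M_0(\nu))}=T_{N_\nu}$.
\end{lemma}

\begin{proof}
Let $\cA$ be the $\beta\gamma$-system of $\exp\fn$ in exponential coordinates, with modes satisfying $[a_{\alpha,i},a^*_{\beta,j}]=\delta_{\alpha,\beta}\delta_{i,-j}$. Consider the parabolic Wakimoto homomorphism $V^k(\fg)\to\cA\otimes U$ \cite[Section 6.3]{F}. It maps the currents of $\fn$ to $\cA$. It maps the Sugawara vector to $\omega_\cA+\omega^{\rm Sug}-\partial\rho_\fn/\kappa$, as one sees by comparing the ordinary Wakimoto realizations of $\fg$ and $\fg_0$.

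Let $\cA'$ be the irreducible $\cA$-module generated by a vector which is annihilated by $a_{\alpha,j}$, $j>0$, and by $a^*_{\alpha,j}$, $j\ge0$. This vector has weight $2\rho_\fn$. Let $N'$ be the $U$-module induced from the irreducible $\fg_0$-module with highest weight $\nu-\rho'$. Then $\tilde M(\nu)=\cA'\otimes N'$ has the character of $M_0(\nu)$. The twist by $x$ adds $\kappa x$ to the weights of $N'$, so $\tilde M(\nu)^x=(\cA')^x\otimes N_\nu$.

The BRST differential acts only on the first factor and on the ghosts. We claim that both $\cA\otimes F$ and $(\cA')^x\otimes F$ have one-dimensional homology. The character term of the differential is removed by conjugation with the exponential of a locally nilpotent operator. This operator is a linear combination of the $a^*_{\alpha,1}$ on $\cA$, and of the $a^*_{\alpha,0}$ on $\cA'$. The remaining complex is a direct sum of finite-dimensional ones, graded by energy and by $x$-weight. Filter it by the number of coordinates and dual ghosts minus the number of their conjugates. The leading term of the differential is then the Koszul differential $\sum a_{\alpha,j}\varphi^\alpha_{-j}$, which has one-dimensional homology. This proves the claim.

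We thus get a homomorphism from $W^k$ to the homology of $\cA\otimes F\otimes U$, which is $U$, and $H(\tilde M(\nu))=N_\nu$. The difference between $\omega$ and $\omega_U$ is a cycle of weight $2$ in $\cA\otimes F$, hence a boundary.
\end{proof}

\subsection{Modular transformation of trace functions.}

For $b\in A$ and $\nu\in\mathsf P$, let $t_b(\nu)$ be the trace of $b$ on the top of $N_\nu$. By part (a) of the next lemma, $t_b$ is a polynomial on $\fh$. Let
\[
\cP=\{t_b\mid b\in A\},\qquad \cP_I=\{t_b\mid b\in[I]\}.
\]
By Weyl's dimension formula, Theorem \ref{th:Ar}(b) and the formula for $\omega_U$, we have
\begin{equation}\label{eq:t}
t_1=\frac{\Pi}{\Pi(\rho_0)},\qquad t_{\zeta b}=\zeta t_b\quad(\zeta\in\CC[\fh]^W),\qquad t_{[\omega]b}(\nu)=\frac{|\nu|^2-|\nu_0|^2}{2\kappa}\,t_b(\nu).
\end{equation}
We use Zhu's operators $Y[a,z]=Y(e^{zL_0}a,e^z-1)=\sum_ja[j]z^{-j-1}$ and the corresponding grading $L[0]$ \cite{Z}. Fix a square root $\sqrt\kappa$.

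\begin{lemma}\label{lem:F}
There are functions $F_a(\nu,\tau)$ on $\fh\times\CC^+$, linear in $a\in W^k$ and $W_0$-anti-invariant in $\nu$, with the following properties.
\begin{enumerate}
\item[(a)] $F_a(\nu,\tau)=T_{N_\nu}(a,\tau)$ for $\nu\in\mathsf P$, and
\[
F_a(\nu,\tau)=q^{|\nu|^2/2\kappa-d/24}\sum_{j\ge0}F_{a,j}(\nu)\,q^j .
\]
The series is a finite sum of products of a polynomial in $\nu$ and a function holomorphic in $|q|<1$. In particular, $F_{a,0}=t_{[a]}$.
\item[(b)] If $a$ has $L[0]$-weight $l$, then for all $\nu\in\fh$:
\[
F_a\Big(\nu,-\frac1\tau\Big)=i^{|\Delta^0_+|}\,\tau^l\int_{\fh_\RR}e^{-2\pi i(\nu|\xi)/\sqrt\kappa}\,F_a(\sqrt\kappa\,\xi,\tau)\,d\xi .
\]
\item[(c)] $F_{a,j}\in\cP$ for all $a$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $F_a$ and prove (a) and (b) for all $a\in U$. For $z\in\fg_0$, the vector $\tilde z=z+\frac12L_1z=z+(\nu_0-\rho_0|z)\vac$ has $L[0]$-weight $1$, and $z\mapsto\tilde z$ extends to an isomorphism of $U$ with $(U,Y[\,,\,])$. By Weyl's character formula, we have for $z\in\fh$:
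\[
\tr_{N_\nu}e^{2\pi i\,o(\tilde z)}q^{L_0-c_k/24}=\chi_\nu(\tau,z):=\frac{q^{|\nu|^2/2\kappa}\sum_{y\in W_0}\epsilon(y)e^{2\pi i(y\nu|z)}}{\psi(\tau,z)},
\]
where
\[
\psi(\tau,z)=\eta(\tau)^{n-1}\prod_{\alpha\in\Delta^0_+}q^{1/12}e^{\pi i(\alpha|z)}\prod_{j\ge1}(1-q^je^{2\pi i(\alpha|z)})(1-q^{j-1}e^{-2\pi i(\alpha|z)}).
\]
The function $\chi_\nu$ is defined, and holomorphic near $z=0$, for every $\nu\in\fh$.

Let $E_{2j}=-B_{2j}/(2j)!+O(q)$ be the Eisenstein series. Zhu's identities \cite{Z} for $T=T_{N_\nu}$ are
\begin{gather}
T(a[0]b)=0,\qquad T(a[-2]b)=-\sum_{j\ge2}(2j-1)E_{2j}\,T(a[2j-2]b),\label{eq:zhu1}\\
T(a[-1]b)=\tr o(a)o(b)q^{L_0-c_k/24}+\sum_{j\ge1}E_{2j}\,T(a[2j-1]b).\label{eq:zhu2}
\end{gather}
Apply \eqref{eq:zhu2} to $a=\tilde z$ and $b=\tilde z[-1]^j\vac$, on each eigenspace of $o(\tilde z)$. This gives
\begin{equation}\label{eq:Z}
\sum_{j\ge0}\frac{(2\pi i)^j}{j!}\,T(\tilde z[-1]^j\vac)=Z_\nu(\tau,z):=e^{-2\pi^2E_2(\tau)\langle z,z\rangle}\chi_\nu(\tau,z).
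\end{equation}

The quotient $U/(U[0]U+U[-2]U)$ is a quotient of the space of $\fg_0$-coinvariants in $S(\fg_0)$. By Chevalley's restriction theorem, it is spanned by the vectors $\tilde z[-1]^j\vac$, $z\in\fh$. Using \eqref{eq:zhu1} and induction on the $L[0]$-weight $l$ of $a$, we obtain
\begin{equation}\label{eq:D}
T_{N_\nu}(a,\tau)=\sum_{j=0}^l\mathcal D_{a,j}(\tau)\,Z_\nu(\tau,z)\big|_{z=0}.
\end{equation}
Here $\mathcal D_{a,j}(\tau)$ is a homogeneous differential operator of order $j$ in $z$. It does not depend on $\nu$, and its coefficients are modular forms of weight $l-j$. We define $F_a(\nu,\tau)$ for all $\nu$ by the right-hand side of \eqref{eq:D}. Then (a) and the anti-invariance are clear. By density of $\mathsf P$, the result is independent of choices and linear in $a$.

To prove (b), we combine the Gaussian integral
\[
e^{2\pi i(\nu|z)/\tau-\pi i|\nu|^2/\kappa\tau}=(-i\tau)^{\frac{n-1}2}e^{\pi i\kappa(z|z)/\tau}\int_{\fh_\RR}e^{-2\pi i(\nu|\xi)/\sqrt\kappa}\,e^{2\pi i(\sqrt\kappa\xi|z)}q^{|\xi|^2/2}\,d\xi
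\]
with the classical formulas (cf.~\cite[Lemma 2.11]{KW})
\[
\psi\Big(-\frac1\tau,\frac z\tau\Big)=(-i)^{|\Delta^0_+|}(-i\tau)^{\frac{n-1}2}e^{\frac{\pi i}\tau\sum_{\alpha\in\Delta^0_+}(\alpha|z)^2}\psi(\tau,z),\qquad
E_2\Big(-\frac1\tau\Big)=\tau^2E_2(\tau)-\frac{\tau}{2\pi i}.
\]
The factors $e^{\pm\pi i\langle z,z\rangle/\tau}$ cancel, and we get
\[
Z_\nu\Big(-\frac1\tau,\frac z\tau\Big)=i^{|\Delta^0_+|}\int_{\fh_\RR}e^{-2\pi i(\nu|\xi)/\sqrt\kappa}\,Z_{\sqrt\kappa\xi}(\tau,z)\,d\xi .
\]
Now (b) follows from \eqref{eq:D}.

To prove (c), let $\mathbb M=\bigoplus_{j\ge0}\mathbb M_j$ be the universal $W^k$-module with top $\mathbb M_0=A$. The algebra $A$ acts on it on the right by endomorphisms. We have $\mathbb M_j=\sum_\beta m_\beta A$, where $m_\beta$ runs over the ordered monomials of degree $j$ in the negative modes of the $d$ strong generators. The number of these monomials is the coefficient of $q^j$ in $\prod_{i\ge1}(1-q^i)^{-d}$. Write $o(a)m_\beta1=\sum_\gamma m_\gamma b_{\gamma\beta}$ with $b_{\gamma\beta}\in A$.

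Let $\nu\in\mathsf P$ and $N=H(M_0(\nu))$. By Theorem \ref{th:Ar}(b), $N$ is a quotient of $\mathbb M\otimes_AN_{\rm top}$. By Lemma \ref{lem:wak}, its graded dimension is $\dim N_{\rm top}\prod_i(1-q^i)^{-d}$. Hence its component of degree $j$ is the direct sum of the spaces $m_\beta N_{\rm top}\cong N_{\rm top}$. The trace of $o(a)$ on this component is therefore $t_b(\nu)$, where $b=\sum_\beta b_{\beta\beta}$. So $F_{a,j}=t_b$.
\end{proof}

\subsection{The numerator of the vacuum module.}\label{sec:num}

The module $U=H(\tilde M(\nu_0))$ contains a non-zero quotient of $W^k$, so $V$ is one of its subquotients. By Theorem \ref{th:Ar},
\[
V\cong H(L(\nu_1))
\]
for a composition factor $L(\nu_1)$ of $\tilde M(\nu_0)$. Comparing the lowest eigenvalues of $L_0$, we see that this factor meets the top of $\tilde M(\nu_0)$. Hence
\begin{equation}\label{eq:nu1}
\nu_1\in\mathsf P\cap W\nu_0\cap(\nu_0+Q).
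\end{equation}
Define a function $c$ on $\fh$, and its symmetrizations $c_\gamma$ for $\gamma\in\fh$, by
\[
\ch L(\nu_1)=\sum_\nu c(\nu)\ch M(\nu),\qquad c_\gamma(\nu)=\sum_{y\in W}\Pi(y\gamma)\,c(y\nu).
\]
The function $c$ is $W_0$-anti-invariant. If $c(\nu)\neq0$, then $\nu\in\nu_0+Q$ and $(|\nu|^2-|\nu_1|^2)/2\kappa\in\ZZ_+$. Moreover $\nu\in\cW\nu_1$, where $\cW$ now denotes the integral Weyl group. It is generated by the reflections of $\fh$ in the hyperplanes $(\nu|\alpha)+j\kappa=0$, for those $\alpha\in\Delta$ and $j\in\ZZ$ for which the number
\begin{equation}\label{eq:int}
(\nu_0|\alpha)+j\kappa=(\rho'|\alpha)+\kappa\,(j-(\alpha|x))
\end{equation}
is an integer.

Suppose that $\kappa=p/u$, where $p,u\in\NN$ are coprime. Then the integrality condition is $j\equiv(\alpha|x)\pmod u$. So $\cW$ has type $\tilde A_{n-1}$, with translation lattice $pQ$. Let $\Lambda$ be the dominant element of $\cW\nu_1$, let $W''$ be its stabilizer, and let $e''=\sum_{y\in W''}y$. Write $\nu_1=w\Lambda$ with $w$ longest in $wW''$. The character formula of Kashiwara and Tanisaki \cite[Theorem 1.1]{KT2} states that $\ch L(\nu_1)=\sum_yD_w(y)\ch M(y\Lambda)$, that is,
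\begin{equation}\label{eq:KT}
c(y\Lambda)=D_w(ye''),\qquad y\in\cW .
\end{equation}

\begin{lemma}\label{lem:num}
\begin{enumerate}
\item[(a)] If $\kappa\notin\QQ_{>0}$, then $c$ has finite support. If $\kappa\in\QQ_{>0}$, then $c$ has polynomial growth.
\item[(b)] $\sum_\nu c(\nu)F_a(\nu,\tau)=0$ for all $a\in I$ and $\tau\in\CC^+$.
\item[(c)] $c_{\nu_1}(\nu_1)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\kappa\notin\QQ$, then $\cW$ is finite by \eqref{eq:int}. If $\kappa\in\QQ_{<0}$, then the support of $c$ lies in the intersection of $\nu_0+Q$ with the ball $|\nu|\le|\nu_1|$. If $\kappa\in\QQ_{>0}$, we use \eqref{eq:KT} and Proposition \ref{prop:growth}. This proves (a).

We have $\ch L(\nu_1)=\sum_{\nu\in\mathsf P}c(\nu)\ch M_0(\nu)$. By Lemma \ref{lem:wak} and anti-invariance,
\begin{equation}\label{eq:TV}
|W_0|\,T_V(a,\tau)=\sum_\nu c(\nu)F_a(\nu,\tau).
\end{equation}
The series converges absolutely by (a) and Lemma \ref{lem:F}(a). This gives (b).

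Take $a=\vac$ in \eqref{eq:TV} and compare the leading coefficients. By \eqref{eq:t}, the sum of $c(\nu)\Pi(\nu)$ over all $\nu$ with $|\nu|^2=|\nu_1|^2$ is non-zero. The $\nu$ that contribute are those occurring in the numerator of the top $\fg$-module of $L(\nu_1)$, so they lie in $W\nu_1$. Hence $c_{\nu_1}(\nu_1)$ is a positive multiple of this sum, which gives (c).
\end{proof}

\subsection{Highest weight modules.}

Let $h_0\in\fh$ act on the Jordan blocks of $f$ by distinct scalars with integer differences. Then $f$ is a principal nilpotent element of the centralizer of $h_0$. We view $h_0$ as an element of $A$. It defines an inner $\ZZ$-grading $B=\bigoplus_jB_j$ on each quotient $B$ of $A$. A simple $B$-module is a \emph{highest weight module} if it has a non-zero vector annihilated by $B_{>0}$. We use the same term for an irreducible $W^k$-module with such a top.

\begin{lemma}\label{lem:hw}
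Let $B$ be a quotient of $A$ such that the subvariety of $S_f$ defined by $\mathrm{gr}\,B$ consists of nilpotent elements.
\begin{enumerate}
\item[(a)] $B$ has finitely many simple highest weight modules.
\item[(b)] If $B$ has a non-zero trace, then it has at least one such module.
\end{enumerate}
\end{lemma}

\begin{proof}
The fixed locus of $h_0$ in $S_f$ is the Kostant slice of the centralizer of $h_0$, and $f$ is its only nilpotent element. So the quotient of $\mathrm{gr}\,B$ by the ideal generated by the elements of non-zero weight is finite-dimensional. Hence there is a finite-dimensional subspace $B'\subset B_0$ with the following property:

($*$) modulo $B'$ and elements of lower filtration degree, each element of $B_0$ of degree $l$ is a sum of products $ab$, where $a\in B_{-j}$, $b\in B_j$, $j>0$ and $\deg a+\deg b\le l$.

\noindent In particular, the algebra $C=B_0/\sum_{j>0}B_{-j}B_j$ is finite-dimensional. The module induced from a simple $C$-module has a unique simple quotient, and these quotients are all the simple highest weight $B$-modules. This proves (a), and reduces (b) to showing that $C\ne0$.

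Let $\mathsf R$ be the local ring of $\CC[t]$ at $t=0$. Let $M$ be the quotient of $\mathsf R\otimes B_0$ by the relations $ab=t^jba$, for $a\in B_{-j}$, $b\in B_j$, $j>0$. In $M$ we have $(1-t^j)ab=t^j[b,a]$, and commutators lower the degree. So by ($*$), $M$ is generated by $B'$.

Suppose that $C=0$. Then $1=\sum_ia_ib_i$, with $a_i$ of negative and $b_i$ of positive weight. Hence $b=\sum_i(ba_i)b_i\in tM$ for all $b\in B_0$, and $M=0$ by Nakayama's lemma.

On the other hand, a non-zero trace $\phi$ on $B$ vanishes on $B_j=[h_0,B_j]$ for $j\ne0$, so it is non-zero on $B_0$. The map $\phi_s(b)=\phi(be^{-sh_0})\in\CC[[s]]$ satisfies $\phi_s(ab)=e^{js}\phi_s(ba)$ for $a\in B_{-j}$, $b\in B_j$. Putting $t=e^s$, we obtain a non-zero $\mathsf R$-linear map $M\to\CC((s))$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:alt}
At least one of the following holds:
\begin{enumerate}
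\item[(i)] all but finitely many complex numbers occur as lowest eigenvalues of $L_0$ on irreducible highest weight $V$-modules;
\item[(ii)] there is a non-zero polynomial $g$ in one variable such that $g(|\nu|^2/2\kappa)\,\cP\subset\cP_I$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:t}, $\cP/\cP_I$ is a subquotient of the $\CC[\fh]^W$-module $\CC[\fh]$. So it is finitely generated, and its support is closed in $\fh/W$. The set of values of $|\nu|^2$ on the support is constructible, hence finite or cofinite. If it is finite, then (ii) follows from the Nullstellensatz.

Suppose that it is cofinite. Let $\mathfrak m$ be the maximal ideal of a point $W\nu$ of the support, and let $h=(|\nu|^2-|\nu_0|^2)/2\kappa$. Let $B$ be the quotient of $A$ by the ideal generated by $[I]$, $\mathfrak m$ and $[\omega]-h$. By \eqref{eq:t}, the map $b\mapsto t_b$ induces a surjection of $B/[B,B]$ onto $\cP/(\cP_I+\mathfrak m\cP)\ne0$. Since $B$ has a central character, Lemma \ref{lem:hw}(b) applies. By Zhu's correspondence, $V$ has an irreducible highest weight module with lowest eigenvalue $h$. Thus (i) holds.
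\end{proof}

\subsection{The Fourier transform of the numerator.}

\begin{proposition}\label{prop:four}
Suppose that condition (ii) of Proposition \ref{prop:alt} holds. Then $\kappa\in\QQ_{>0}$, and for each $\gamma\in\fh$ the translates of $c_\gamma$ by $Q$ span a finite-dimensional space.
\end{proposition}

\begin{proof}
Consider the distribution
\[
\Theta(\xi)=\sum_\nu c(\nu)\,e^{-2\pi i(\nu|\xi)/\sqrt\kappa}
\]
on $\fh_\RR$. By Lemma \ref{lem:num}(a), it is a finite sum of exponentials if $\kappa\notin\QQ_{>0}$, and a periodic distribution if $\kappa\in\QQ_{>0}$. In both cases it can be paired term by term with the product of a polynomial and $q^{|\xi|^2/2}$. The ideal $I$ is graded by $L[0]$. So Lemma \ref{lem:num}(b) at the point $-1/\tau$, together with Lemma \ref{lem:F}(b), gives
\begin{equation}\label{eq:kill}
\langle\Theta,\,F_a(\sqrt\kappa\,\xi,\tau)\rangle=0,\qquad a\in I,\ \tau\in\CC^+ .
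\end{equation}

For a polynomial $P$ on $\fh$, define a distribution $\mu_P$ on $\RR$ by
\[
\langle\mu_P,\varphi\rangle=\langle\Theta,\,P(\sqrt\kappa\,\xi)\,\varphi(|\xi|^2/2)\rangle .
\]
It is supported on $[0,\infty)$, and $e^{-\varepsilon s}\mu_P(s)$ is tempered for every $\varepsilon>0$. By Lemma \ref{lem:F}(a), the same is true of the locally finite sum $\sum_j\mu_{F_{a,j}}(s-j)$. The pairing of this sum with $e^{2\pi i\tau s}$ is $q^{d/24}$ times the left-hand side of \eqref{eq:kill}. Since the Laplace transform is injective,
\begin{equation}\label{eq:rec}
\sum_{j\ge0}\mu_{F_{a,j}}(s-j)=0,\qquad a\in I .
\end{equation}

Let $\Sigma=\{s\in\RR\mid g(s)=0\}+\ZZ$. We claim that $\mu_P$ is supported on $\Sigma$ for all $P\in\cP$. We show by induction on $l\in\ZZ_+$ that all these distributions vanish on $(-\infty,l)\setminus\Sigma$. This is clear for $l=0$. Given $P\in\cP$, choose $a\in I$ with $F_{a,0}=g(|\nu|^2/2\kappa)P$. Then \eqref{eq:rec} becomes
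\[
g(s)\,\mu_P(s)=-\sum_{j\ge1}\mu_{F_{a,j}}(s-j).
\]
By Lemma \ref{lem:F}(c) and the inductive assumption, the right-hand side vanishes on $(-\infty,l+1)\setminus\Sigma$. Since $g$ has no zeros there, the claim follows.

Let $\Xi=\{\xi\in\fh_\RR\mid|\xi|^2/2\in\Sigma\}$, a locally finite union of spheres, and let
\[
G(\xi)=\sum_{y\in W}\Pi(y\xi)\,\Theta(y\xi).
\]
By \eqref{eq:t}, $\cP$ contains $\Pi\cdot\CC[\fh]^W$. So for $\varphi\in C_c^\infty(\RR\setminus\Sigma)$, the distribution $\varphi(|\xi|^2/2)G$ annihilates all $W$-invariant polynomials. It is $W$-invariant, so it annihilates all polynomials. It has compact support, so it is zero. Thus
\begin{equation}\label{eq:supp}
\operatorname{supp}G\subset\Xi .
\end{equation}

If $\kappa\notin\QQ_{>0}$, then $G(\xi)=\sum_\nu c_\xi(\nu)e^{-2\pi i(\nu|\xi)/\sqrt\kappa}$ is a finite sum, hence real analytic, and $G=0$ by \eqref{eq:supp}. Distinct exponentials are linearly independent over the polynomials. So $c_\xi(\nu)=0$ identically in $\xi$ and $\nu$, which contradicts Lemma \ref{lem:num}(c).

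Hence $\kappa\in\QQ_{>0}$. Let $\Gamma=N\sqrt\kappa\,Q$, where the integer $N$ is so divisible that $\Gamma$ is an even lattice and $(\nu|\gamma)\in\sqrt\kappa\,\ZZ$ for all $\nu\in\ZZ\nu_0+Q$, $\gamma\in\Gamma$. Then $\Theta$ is $\Gamma$-periodic, and
\begin{equation}\label{eq:shift}
G(\xi+\gamma)=\sum_{y\in W}\Pi(y\xi+y\gamma)\,\Theta(y\xi),\qquad\gamma\in\Gamma .
\end{equation}

Let $r=|\Sigma/\ZZ|$. Let $\xi_0\in\fh_\RR$ be a point for which $(\xi_0|\gamma)$, $\gamma\in\Gamma$, takes more than $r$ values modulo $\ZZ$, and let $\Gamma'=\{\gamma\in\Gamma\mid\xi_0+\gamma\notin\Xi\}$. Since
\[
|\xi_0+\gamma|^2/2\equiv|\xi_0|^2/2+(\xi_0|\gamma)\pmod\ZZ,
\]
the lattice $\Gamma$ is covered by $r+1$ translates of $\Gamma'$. So $\Gamma'$ is Zariski dense in $\fh$.

The right-hand side of \eqref{eq:shift} is a polynomial in $\gamma$ whose coefficients are distributions in $\xi$. These coefficients are linear combinations of its values at finitely many points of $\Gamma'$. By \eqref{eq:supp}, they vanish near $\xi_0$. Taking the part of degree $|\Delta_+^0|$ in $\gamma$, we find that
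\[
\Theta_\gamma(\xi):=\sum_{y\in W}\Pi(y\gamma)\,\Theta(y\xi)=\sum_\nu c_\gamma(\nu)\,e^{-2\pi i(\nu|\xi)/\sqrt\kappa}
\]
vanishes near $\xi_0$, for every $\gamma\in\fh$.

Therefore $\Theta_\gamma$ is a distribution on the torus $\fh_\RR/\Gamma$ supported on the finite set $\frac1{r!}\Gamma^*/\Gamma$. Its multiples by smooth functions form a finite-dimensional space. A translation of $c_\gamma$ by an element of $Q$ multiplies $\Theta_\gamma$ by a character of the torus, so the proposition follows.
\end{proof}

\section{The main theorems.}

\subsection{Quasi-lisse $W$-algebras.}

\begin{theorem}\label{th:A}
Let $f$ be a nilpotent element of $\sln$, $n\ge2$, and let $k\in\CC$, $k\ne-n$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $k$ has the form \eqref{eq:adm} and $f^u=0$;
\item[(ii)] $W_k(\sln,f)$ is quasi-lisse;
\item[(iii)] $W_k(\sln,f)$ has finitely many irreducible highest weight modules.
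\end{enumerate}
If they fail, then all but finitely many complex numbers occur as lowest eigenvalues of $L_0$ on irreducible highest weight $W_k(\sln,f)$-modules.
\end{theorem}

\begin{proof}
Assume (i). By \cite{A2}, the reduction of $V_k(\fg)$ is a non-zero quotient of $W^k$ with associated variety $\bar\OO_u\cap S_f$. So $X_V$ is a Poisson subvariety of the nilpotent part of $S_f$, and (ii) holds.

Assume (ii). A homogeneous invariant polynomial of positive degree on $\fg$ is constant on symplectic leaves, so it takes finitely many values on $X_V$. Since $X_V$ is stable under the contracting $\CC^\times$-action on $S_f$, the polynomial vanishes on $X_V$. Thus $X_V$ consists of nilpotent elements. It contains the variety of $\mathrm{gr}(A/[I])$, because the latter algebra is a quotient of Zhu's $C_2$-algebra of $V$. So (iii) follows from Lemma \ref{lem:hw}(a).

By Proposition \ref{prop:alt}, both the implication (iii)$\Rightarrow$(i) and the last assertion will follow if we derive (i) from condition (ii) of that proposition. Assume this condition. By Proposition \ref{prop:four}, $\kappa=p/u$ with coprime $p,u\in\NN$. Let $\cW$, $\Lambda$, $W''$, $e''$ and $w$ be as in Section \ref{sec:num}, and let
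\[
W'=\{y\in W\mid y\nu_0-\nu_0\in Q\},\qquad e'=\sum_{y\in W'}\Pi(y\nu_1)\,y .
\]
The group $W'$ is generated by the reflections in the roots $\alpha$ with $(\alpha|x)\in u\ZZ$. These are the integral roots with $j=0$ in \eqref{eq:int}, so $W_0\subset W'$ are standard parabolic subgroups of $\cW$. The function $y\mapsto\Pi(y\nu_1)$ is a matrix coefficient of the self-dual representation $\sigma$ of $W'$ generated by $\Pi$. Hence $e'$ lies in the corresponding simple ideal of $\CC[W']$. Since $w\Lambda=\nu_1\in\mathsf P$, the element $w$ is shortest in $W_0w$.

For $\nu\in\nu_0+Q$, only the elements of $W'$ contribute to the sum defining $c_{\nu_1}(\nu)$. So by \eqref{eq:KT},
\[
\Phi(y):=D_w(e'ye'')=c_{\nu_1}(y\Lambda),\qquad y\in\cW .
\]
By Lemma \ref{lem:num}(c), $\Phi(w)\ne0$. By Proposition \ref{prop:four}, $c_{\nu_1}$ is annihilated by an ideal of finite codimension in the group algebra of the translation lattice $pQ$. If $\fa$ is the intersection of this ideal with $Z$, then $\Phi(\fa R)=0$. Proposition \ref{prop:cell} now gives $w=1$.

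As $w$ is longest in $wW''$, it follows that $W''=\{1\}$. So $\nu_1$ is regular for $\cW$, and by \eqref{eq:nu1} so is $\nu_0\in W'\nu_1$. By \eqref{eq:int}, this means that $p$ divides none of the numbers $(\rho'|\alpha)$, $\alpha\in\Delta$. These numbers include $1,\dots,n-1$, so $p\ge n$.

Finally, $D_1=\epsilon$, so
\[
0\ne\Phi(1)=\sum_{y\in W'}\epsilon(y)\,\Pi(y\nu_1).
\]
The degree of a non-zero $W'$-anti-invariant polynomial is at least the number of reflections in $W'$, while $\deg\Pi$ is the number of reflections in $W_0$. Hence $W'=W_0$, and no root satisfies $(\alpha|x)=u$. Thus $m\le u$, that is, $f^u=0$.
\end{proof}

\subsection{Rational $W$-algebras.}

\begin{theorem}\label{th:B}
Let $f$ be a nilpotent element of $\sln$, $n\ge2$, and let $k\in\CC$, $k\ne-n$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] the pair $(k,f)$ is exceptional, that is, $k$ has the form \eqref{eq:adm} and $f\in\OO_u$;
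\item[(ii)] $W_k(\sln,f)$ is rational;
\item[(iii)] $W_k(\sln,f)$ is semisimple;
\item[(iv)] $W_k(\sln,f)$ is lisse;
\item[(v)] the Zhu algebra of $W_k(\sln,f)$ is finite-dimensional;
\item[(vi)] $W_k(\sln,f)$ has at most countably many irreducible modules.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (i) implies (iv) by \cite{A2} and (iii) by \cite{AE}, hence (ii) by \cite{Z}. Each of (iii) and (iv) implies (v) \cite{Z}, \cite{DLM}. Each of (ii) and (v) implies (vi).

We deduce (v) from (vi) by Amitsur's argument. The algebra $B=A/[I]$ is Noetherian and has countable dimension. Suppose that it is infinite-dimensional. Then the finitely generated commutative algebra $\mathrm{gr}\,B$ has a non-nilpotent homogeneous element of positive degree. Any lift $b\in B$ of this element is transcendental over $\CC$. Those inverses $(b-t)^{-1}$, $t\in\CC$, which exist are linearly independent, so there are only countably many of them. In a Noetherian ring a left invertible element is invertible. Hence, for uncountably many $t$, the element $b-t$ lies in a maximal left ideal, and $t$ is an eigenvalue of $b$ on a simple module. A simple module has countable dimension, so it accounts for only countably many $t$. This contradicts (vi).

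It remains to deduce (i) from (v). By Theorem \ref{th:A}, $k$ has the form \eqref{eq:adm} and $f\in\bar\OO_u$. In this case the reduction of $V_k(\fg)$ is simple \cite[Theorem 4.5]{AEM}, so it equals $V$. Then $B$ is the reduction of the Zhu algebra of $V_k(\fg)$, and the latter has associated variety $\bar\OO_u$ \cite[Theorems 8.1 and 9.5]{A3}. The reduction of a Harish-Chandra bimodule intersects its variety with $S_f$ \cite{Gi}. So the variety of $\mathrm{gr}\,B$ is $\bar\OO_u\cap S_f$, whose dimension is the codimension of the orbit of $f$ in $\bar\OO_u$. By (v) this dimension is $0$, hence $f\in\OO_u$.
\end{proof}

\begin{corollary}
For $k\neq-n$, the simple principal $W$-algebra $W_k(\sln)$ is semisimple, or lisse, iff $k+n=p/u$ with coprime integers $p,u\ge n$.
\end{corollary}

\begin{remark}
Neither theorem extends to all types. The vertex algebra $V_{-2}(so_8)$ is quasi-lisse and its minimal $W$-algebra is lisse, although the level is not admissible \cite{AM}. This agrees with the failure of (C4): the affine Weyl group of type $\tilde D_4$ has a finite two-sided cell other than $\{1\}$.
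\end{remark}

\begin{thebibliography}{AEM}

\bibitem[ADS]{ADS} D. Adamovi\'c, X. Dai, K. Sun, \emph{Classification of quasi-lisse simple affine vertex algebras}, arXiv:2611.12723.

\bibitem[A1]{A1} T. Arakawa, \emph{Representation theory of $W$-algebras, II}, Adv. Stud. Pure Math. 61 (2011); arXiv:0802.1564.

\bibitem[A2]{A2} T. Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, IMRN (2015), 11605--11666.

\bibitem[A3]{A3} T. Arakawa, \emph{Rationality of $W$-algebras: principal nilpotent cases}, Ann. of Math. 182 (2015).

\bibitem[ACK]{ACK} T. Arakawa, T. Creutzig, K. Kawasetsu, \emph{On lisse non-admissible minimal and principal $W$-algebras}, arXiv:2408.04584.

\bibitem[AE]{AE} T. Arakawa, J. van Ekeren, \emph{Rationality and fusion rules of exceptional $W$-algebras}, arXiv:1905.11473.

\bibitem[AEM]{AEM} T. Arakawa, J. van Ekeren, A. Moreau, \emph{Singularities of nilpotent Slodowy slices and collapsing levels of $W$-algebras}, arXiv:2102.13462.

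\bibitem[AM]{AM} T. Arakawa, A. Moreau, \emph{Joseph ideals and lisse minimal $W$-algebras}, J. Inst. Math. Jussieu 17 (2018).

\bibitem[BK]{BK} J. Brundan, A. Kleshchev, \emph{Representations of shifted Yangians and finite $W$-algebras}, Mem. Amer. Math. Soc. 196 (2008).

\bibitem[CM]{CM} T. Creutzig, A. Milas, \emph{False theta functions and the Verlinde formula}, Adv. Math. 262 (2014).

\bibitem[DK]{DK} A. De Sole, V. G. Kac, \emph{Finite vs affine $W$-algebras}, Japan. J. Math. 1 (2006).

\bibitem[DLM]{DLM} C. Dong, H. Li, G. Mason, \emph{Twisted representations of vertex operator algebras}, Math. Ann. 310 (1998); \emph{Modular invariance of trace functions in orbifold theory and generalized Moonshine}, Comm. Math. Phys. 214 (2000).

\bibitem[EKV]{EKV} A. G. Elashvili, V. G. Kac, E. B. Vinberg, \emph{On exceptional nilpotents in semisimple Lie algebras}, J. Lie Theory 19 (2009).

\bibitem[F]{F} E. Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge Univ. Press, 2007.

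\bibitem[Ge]{Ge} M. Geck, \emph{Kazhdan--Lusztig cells and the Murphy basis}, Proc. London Math. Soc. 93 (2006).

\bibitem[G]{G} N. Genra, \emph{Screening operators and parabolic inductions for affine $W$-algebras}, Adv. Math. 369 (2020).

\bibitem[Gi]{Gi} V. Ginzburg, \emph{Harish-Chandra bimodules for quantized Slodowy slices}, Represent. Theory 13 (2009).

\bibitem[GK]{GK} M. Gorelik, V. G. Kac, \emph{Characters of highest weight modules over affine Lie algebras are meromorphic functions}, arXiv:0704.2876.

\bibitem[KRW]{KRW} V. G. Kac, S.-S. Roan, M. Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. 241 (2003).

\bibitem[KW]{KW} V. G. Kac, M. Wakimoto, \emph{On rationality of $W$-algebras}, Transform. Groups 13 (2008); arXiv:0711.2296.

\bibitem[KT1]{KT1} M. Kashiwara, T. Tanisaki, \emph{Parabolic Kazhdan--Lusztig polynomials and Schubert varieties}, J. Algebra 249 (2002).

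\bibitem[KT2]{KT2} M. Kashiwara, T. Tanisaki, \emph{Characters of irreducible modules with non-critical highest weights over affine Lie algebras}, in: Representations and quantizations (Shanghai, 1998), 2000.

\bibitem[Ka]{Ka} K. Kawasetsu, \emph{$W$-algebras with non-admissible levels and the Deligne exceptional series}, arXiv:1505.06985.

\bibitem[KS]{KS} V. Krylov, K. Suzuki, \emph{Affine Kazhdan--Lusztig polynomials on the subregular cell in non simply-laced Lie algebras: with an application to character formulae} (appendix with R. Bezrukavnikov), arXiv:2401.06605.

\bibitem[La]{La} G. Laumon, \emph{Faisceaux automorphes li\'es aux s\'eries d'Eisenstein}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[L1]{L1} G. Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph Series 18, 2003.

\bibitem[L2]{L2} G. Lusztig, \emph{Cells in affine Weyl groups, IV}, J. Fac. Sci. Univ. Tokyo 36 (1989), 297--328.

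\bibitem[M]{M} R. McRae, \emph{On rationality for $C_2$-cofinite vertex operator algebras}, arXiv:2108.01898.

\bibitem[SYZ]{SYZ} P. Shan, W. Yan, Q. Zhao, \emph{Associated varieties of simple affine vertex algebras at rational levels}, arXiv:2606.08990; \emph{Affine vertex algebras and an affine analog of Barbasch--Vogan's construction}, arXiv:2608.00428.

\bibitem[X]{X} N. Xi, \emph{The based ring of two-sided cells of affine Weyl groups of type $\tilde A_{n-1}$}, Mem. Amer. Math. Soc. 157 (2002), no. 749.

\bibitem[Z]{Z} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. 9 (1996).

\end{thebibliography}

\end{document}
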